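\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MS}{\mathrm{MString}}
\newcommand{\BS}{\mathrm{BString}}
\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hExt}{\widehat{\operatorname{Ext}}}
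\newcommand{\hH}{\widehat{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ps}{\operatorname{ps}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Frobenius Characteristic Numbers and String Bordism at Odd Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the string bordism groups away from the prime $2$, in all dimensions. The open case is the prime $3$. Twisting by the regular representation of $C_3$ turns Pontryagin classes into $\TMF$-valued characteristic classes, and in Tate cohomology this operation is a Frobenius homomorphism. We prove that the resulting characteristic numbers identify the $3$-torsion of $\pi_*\MS$ with a sum of shifted copies of the $3$-torsion of $\pi_*\tmf$, one for each partition with no part equal to $1$. As an application, these numbers and the Pontryagin numbers determine a string bordism class up to $2$-primary torsion.
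\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and Main Results}

String bordism follows unoriented, oriented and spin bordism in the Whitehead tower of $\mathrm{BO}$, and it is the first theory in that tower whose coefficient groups are unknown. The classical computations suggest what an answer should look like. Conner and Floyd (\cite{CF}) found the torsion in $\mathrm{SU}$-bordism, and Anderson, Brown and Peterson (\cite{ABP66}, \cite{ABP67}) used $\mathrm{KO}$-valued characteristic numbers to detect it and to compute spin bordism. For string manifolds, the orientation $\MS\to\tmf$ of Ando, Hopkins and Rezk (\cite{AHR}) makes topological modular forms the natural replacement for $\mathrm{KO}$.

There is no $p$-torsion in $\pi_*\MS$ for $p\geq5$ (\cite{Gia71}, \cite{Hov08}), so the problem is concentrated at $2$ and $3$. The prime $3$ was taken up by Hovey and Ravenel (\cite{HR}). They proved that the $3$-torsion has exponent $3$ and that the Adams--Novikov spectral sequence has differentials of only two lengths, and they computed it in a range. More recently, Devalapurkar (\cite{Dev}) showed that $\pi_*\MS\to\pi_*\tmf$ is surjective, and Lorman, McTague and Ravenel (\cite{LMR}) reported progress on the $3$-local homotopy type. To our knowledge the $3$-primary groups have been determined only in a finite range of dimensions. In this paper we determine all of them.

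Our characteristic classes are analogous to a construction of Carmeli and Luecke (\cite{CL}). They produce characteristic classes with values in Tate fixed points by twisting with a representation, and they show that twisting with the regular representation of $C_p$ gives the Frobenius, expressed as a $p$-fold product. Their groups act trivially on the coefficients. We instead let $C_3$ act on $\TMF(2)$ by permuting the points of order two on an elliptic curve. Twisting by the regular representation then takes a polynomial $c$ in the Pontryagin classes, of degree divisible by $12$, to a class in the $3$-local $\TMF$-cohomology of $\BSO$ with leading term $c^3$ (Construction~\ref{con_twist}).

For a partition $J=(j_1,\dots,j_m)$ of $|J|$, we apply this to $c=p_{3j_1}\cdots p_{3j_m}$ and obtain a characteristic number
\[\zeta_J\colon\pi_n\MS_{(3)}\to\pi_{n-36|J|}\TMF_{(3)}.\]
The empty partition gives the Witten genus. Recall that the torsion of $\pi_*\tmf_{(3)}$ is the torsion of $\pi_*\TMF_{(3)}$ in nonnegative degrees. It consists of one $\Z/3$ in each degree $72a+\epsilon$, where $a\geq0$ and
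\[\epsilon\in\mathcal E:=\{3,10,13,20,27,30,37,40\}.\]

\begin{introthm}[\ref{thm_main}]\label{intro_main}
For every $n$, the numbers $\zeta_J$ define an isomorphism
\[\Tors\pi_n\MS_{(3)}\xrightarrow{\ \cong\ }\bigoplus_J\Tors\pi_{n-36|J|}\tmf_{(3)},\]
where $J$ runs over the partitions with no part equal to $1$.
\end{introthm}

This gives the groups in closed form. Define integers $g(m)$ by
\[\sum_{m\geq0}g(m)q^m=\frac{1}{1-q^2}\prod_{i\geq2}\frac1{1-q^i}=1+2q^2+q^3+4q^4+3q^5+8q^6+7q^7+\cdots.\]

\begin{cor}[\ref{cor_groups}]
The odd torsion subgroup of $\pi_n\MS$ is $(\Z/3)^{g(m)}$ if $n=36m+\epsilon$ with $m\geq0$ and $\epsilon\in\mathcal E$, and is zero otherwise. A string manifold is zero in $\pi_*\MS[\frac12]$ if and only if its Pontryagin numbers and all of its numbers $\zeta_J$ vanish.
\end{cor}

In particular, the Witten genus is injective on odd torsion below dimension $75$, and fails to be so in dimension $75$. Behind Theorem~\ref{intro_main} is a computation of the Adams--Novikov spectral sequence in positive filtration.

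\begin{introthm}[\ref{thm_E2}, \ref{cor_mult}]\label{intro_E2}
In positive filtration, the $3$-primary Adams--Novikov $E_2$-term of $\MS$ agrees with
\[\Lambda(\alpha)\otimes\F_3[\beta,\Delta,w_2,w_3,\dots],\]
where $\alpha$, $\beta$, $\Delta$ and $w_i$ have bidegrees $(1,4)$, $(2,12)$, $(0,24)$ and $(0,36i)$. The $w_i$ can be chosen to be permanent cycles. The differentials are then generated by $d_5(\Delta)=\pm\alpha\beta^2$ and $d_9(\alpha\Delta^2)=\pm\beta^5$.
\end{introthm}

Section~\ref{sec_twist} constructs the characteristic numbers. Section~\ref{sec_tate} computes the Tate cohomology of the operation $P^1$ on $\MS$ and on $\tmf$, and finds that the image of the Frobenius accounts exactly for the difference between them. Section~\ref{sec_anss} deduces the two theorems. Finally, Section~\ref{sec_app} collects some consequences. We prove nothing about the prime $2$.

\subsection{Conventions}
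Everything is localized at $3$ unless otherwise stated. We put $k=\F_3$, and ordinary homology has coefficients in $k$. Comodules are over $\BP_*\BP$ and concentrated in degrees divisible by $4$, and $\Ext(X)$ means $\Ext_{\BP_*\BP}(\BP_*,X)$. We write $\alpha\in\Ext^{1,4}(\BP_*)$ and $\beta\in\Ext^{2,12}(\BP_*)$ for the usual generators, and
\[I=(3,v_1,v_2,\dots),\qquad M=\BP_*\MS,\qquad T=\BP_*\tmf.\]
The letter $J$ always denotes a partition with no part equal to $1$.

\subsection{Acknowledgments}
Several ideas below are borrowed. The link between the regular representation and the Frobenius is taken from \cite{CL}, although we do not use its theorems, and the product over conjugates in Construction~\ref{con_twist} is the usual multiplicative norm. The plan of mapping out by characteristic classes and comparing Margolis homology is that of \cite{ABP67}. Theorem~\ref{intro_E2} is modeled on Novikov's computation for $\mathrm{MSU}$ (\cite{Nov}). The importance of $P^1$ for this problem is clear in \cite{HR}, \cite{LMR} and \cite{Cha}. The Künneth formula of Lemma~\ref{lem_kunneth} and the Tate cohomology of the comodule $K$ below appear in Belmont's work on the $\beta$-inverted cohomology of the reduced powers (\cite{Bel}). Lemma~\ref{lem_hurewicz} is a vanishing line argument of the kind developed in \cite{MW}.

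\section{Twisting by the regular representation and the Frobenius genus}\label{sec_twist}

In this section we construct the numbers $\zeta_J$, give a formula for their effect on $\BP$-homology, and show that in Tate cohomology they assemble into a ring homomorphism.

\subsection{The known input}

Let $A=\Z_{(3)}[b_2,b_4,b_6]$ with $|b_i|=2i$. It carries the curve
\[y^2=x^3+b_2x^2+b_4x+b_6,\]
and the translations $x\mapsto x+r$ define a Hopf algebroid $(A,A[r])$. The $3$-typification of the coordinate $-x/y$ gives a map $(\BP_*,\BP_*\BP)\to(A,A[r])$, which sends $t_1$ to a unit multiple of $r$. For a spectrum $X$ with free $\BP$-homology we put $A^*X=\operatorname{Hom}_{\BP_*}(\BP_*X,A)$, and likewise for $A$-algebras.

\begin{fact}[Hopkins--Mahowald--Miller; see \cite{Bau}, \cite{DFHH}, \cite{Mat}]\label{fact_tmf}\leavevmode
\begin{enumerate}
\item The ring $T$ classifies curves as above, up to translation, together with a $3$-typical coordinate strictly isomorphic to the given one. Thus comodule maps $N\to T$ correspond to $(A,A[r])$-comodule maps $A\otimes_{\BP_*}N\to A$. Using the translation to arrange $t_1=0$ gives $T\cong A[t_2,t_3,\dots]$.
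\item The ring $\Ext^0(T)$ is generated by the modular forms $c_4,c_6,\Delta$, of degrees $8,12,24$. The map
\[\Ext(T)\to\beta^{-1}\Ext(T)=\Lambda(\alpha)\otimes k[\beta^{\pm1},\Delta]\]
is an isomorphism in positive filtration. In filtration zero its kernel is $(3,c_4,c_6)$.
\item The ideal $(3,c_4,c_6)$ consists of permanent cycles. Up to sign, the nonzero differentials are
\[d_5(\beta^j\Delta^a)=\alpha\beta^{j+2}\Delta^{a-1}\quad(3\nmid a),\qquad d_9(\alpha\beta^j\Delta^{3a+2})=\beta^{j+5}\Delta^{3a}.\]
The same statements hold for $\TMF$, with $\Delta$ inverted.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact_string}\leavevmode
\begin{enumerate}
\item (\cite{Gia69}) The ring $H^*\BS$ is polynomial, with one generator in each degree $4j\geq8$. If $2j$ is not of the form $3^a+1$, the generator can be taken to be $p_j$. In degree $2\cdot3^a+2$, with $a\geq1$, it can be taken to be any class restricting to the polynomial generator $\pm Q_a\iota$ on the fiber $K(\Z,3)$ of $\BS\to\BSpin$. The classes $p_1$ and $p_2$ vanish. In particular, $M$ is free over $\BP_*$ and $M/I=H_*\MS$.
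\item (\cite{HR}) If $Y=S^0\cup e^4\cup e^8$ is the $8$-skeleton of $\BP$, then $\MS\wedge Y$ is a wedge of suspensions of $\BP$.
\item (\cite{AHR}, \cite{Dev}) There is a ring map $\MS\to\tmf$, and it is surjective on $\pi_8$ and $\pi_{12}$.
\end{enumerate}
\end{fact}

We write $\phi\colon M\to T$ for the map induced by (3), and $U\in A^0\MS$ for the corresponding Thom class. It is multiplicative and translation invariant.

\subsection{The construction}

Let $A'=\Z_{(3)}[\theta_1,\theta_2,\theta_3]$ be the ring over which the cubic factors as $\prod_l(x-\theta_l)$, so that $A=(A')^{\Sigma_3}$. Each $1/(x-\theta_l)$ is an even function on the formal group, with leading term the square of the coordinate, and it is invariant under translation. Its elementary symmetric functions, evaluated at the Pontryagin roots, are classes $p_j^{(l)}\in(A')^{4j}\BSO$. For a homogeneous $c\in\Z[p_1,p_2,\dots]$, let $c^{(l)}$ be the same polynomial in the $p_j^{(l)}$, and put
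\begin{equation}\label{eq_norm}
N(c)=c^{(1)}c^{(2)}c^{(3)}.
\end{equation}
This class is $\Sigma_3$-invariant, so it lies in $A^{3|c|}\BSO$. It is also translation invariant. By Fact~\ref{fact_tmf}(1), the class $N(c)U$ therefore defines a comodule map
\[\Phi_c\colon M\to\Sigma^{3|c|}T.\]

We now realize $\Phi_c$ by a map of spectra. Recall that $\TMF(2)$ is an $\mathbb E_\infty$ ring with an action of $\Sigma_3$, that its homotopy fixed points are $\TMF$, and that $\pi_*\TMF(2)=A'[\Delta^{-1}]/(\theta_1)$ (\cite{Sto}). By translation invariance, the action permutes the images of the $c^{(l)}$ in $\TMF(2)^*\BSO$.

\begin{construction}\label{con_twist}
Suppose that $m=|c|$ is divisible by $12$. Put $R=\TMF(2)$, and let $\rho$ be the real regular representation of $C_3\subset\Sigma_3$. Consider the map of spectra with $C_3$-action
\[\Sigma^\infty_+\BSO\xrightarrow{\ \mathrm{diag}\ }(\Sigma^\infty_+\BSO)^{\wedge3}\xrightarrow{\ (c^{(1)})^{\wedge3}\ }S^{m\rho}\wedge R^{\wedge3}\longrightarrow S^{m\rho}\wedge R.\]
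Here $R^{\wedge3}$ is the free $\mathbb E_\infty$ ring with $C_3$-action on the $\mathbb E_\infty$ ring $R$, and the last arrow is the counit. On underlying spectra the composite is the product of the three conjugates of $c^{(1)}$, which is $N(c)$.

The bundle $m\rho$ over $BC_3$ admits a string structure, because $\rho$ is spin and $\frac{p_1}2(m\rho)=m\cdot\frac{p_1}2(\rho)$ is zero in $H^4(BC_3;\Z)=\Z/3$. The string orientation thus gives an equivariant equivalence $S^{m\rho}\wedge\TMF\simeq\Sigma^{3m}\TMF$, and by base change $S^{m\rho}\wedge R\simeq\Sigma^{3m}R$. We obtain a class in the $R^{hC_3}$-cohomology of $\BSO$. Half of its transfer to $R^{h\Sigma_3}$ is a class
\[\widetilde N(c)\in\TMF^{3m}\BSO.\]
Since $N(c)$ is $\Sigma_3$-invariant, the image of $\widetilde N(c)$ in $R^{3m}\BSO$ is $N(c)$.
\end{construction}

\begin{defn}
For $J=(j_1,\dots,j_m)$ put $p_{3J}=p_{3j_1}\cdots p_{3j_m}$ and $\Phi_J=\Phi_{p_{3J}}$. Let
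\[\zeta_J\colon\MS\to\Sigma^{36|J|}\TMF\]
be the product of $\widetilde N(p_{3J})$ with the Thom class.
\end{defn}

\begin{lem}\label{lem_realize}
On $\BP$-homology, $\zeta_J$ induces $\Phi_J$ followed by $T\to T[\Delta^{-1}]$.
\end{lem}
\begin{proof}
The map $\BP_*\TMF\to\BP_*\TMF(2)$ is faithfully flat, so it suffices to compare the two maps after composing with it. Both are then induced by the class $N(p_{3J})U\in\TMF(2)^*\MS$.
\end{proof}

\subsection{The Frobenius genus}

Let $\ev\colon A'\to k$ send $\theta_l$ to $l$. This is evaluation at the supersingular curve $y^2=x^3-x$, so it kills $c_4$ and $c_6$ and sends $\Delta$ to $1$. Hence the image in $k[\Delta]$ of a homogeneous element of $\Ext^0(T)$ is determined by its degree and its value under $\ev$. For homogeneous $\xi\in\Ext^0(M)$, with reduction $\ov\xi\in H_*\MS$, define
\[\psi(\xi)(c)=\ev\Phi_c(\xi).\]

\begin{prop}\label{prop_genus}
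The expression $\psi(\xi)(c)$ is additive in $c$, and it defines a homomorphism of ungraded rings
\[\psi\colon\Ext^0(M)\to H_*\BSO.\]
We have $\psi(\xi)(c)=0$ if $3|c|>|\xi|$, and $\psi(\xi)(c)=\langle c^3U,\ov\xi\rangle$ if $3|c|=|\xi|$.
\end{prop}
\begin{proof}
At the point $\ev$, a cyclic permutation of the $\theta_l$ is a translation. So if $f\in A'$ is translation invariant, then $\ev(\sum_{g\in C_3}gf)=3\ev(f)=0$.

Expanding \eqref{eq_norm} shows that $N(c+c')-N(c)-N(c')$ is a sum over $C_3$ of the conjugates of a translation invariant class. Since $\xi$ is primitive, pairing with $\xi$ gives an element of the form just considered. This proves additivity. Applying the same argument on $\BSO\times\BSO$ to the Whitney sum formula $c\mapsto\sum c'\otimes c''$ gives
\[\psi(\xi\eta)(c)=\sum\psi(\xi)(c')\,\psi(\eta)(c'').\]
The last assertion holds because $A$ vanishes in negative degrees, and $N(c)$ reduces to $c^3$ modulo the elements of positive degree.
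\end{proof}

\begin{cor}\label{cor_linear}
Suppose that $\widetilde\Delta\in\Ext^{0,24}(M)$ satisfies $\phi(\widetilde\Delta)=\Delta$. Then $\Phi_c(\widetilde\Delta\xi)=\Delta\Phi_c(\xi)$ in $k[\Delta]$, for all $c$ and all $\xi\in\Ext^0(M)$.
\end{cor}
\begin{proof}
It suffices to show that $\psi(\widetilde\Delta)=1$. Its components lie in degrees $0$, $4$ and $8$. The first is $\ev(\Delta)=1$. The second vanishes because $\Ext^{0,12}(T)$ is spanned by $c_6$. The third vanishes because $p_1=p_2=0$ in $H^*\BS$.
\end{proof}

\begin{rem}
Formula \eqref{eq_norm} and Proposition~\ref{prop_genus} are the counterparts of the product formula and of the identification with the Frobenius in \cite{CL}. Here the Tate spectrum $\TMF(2)^{tC_3}$ is zero, so the Frobenius is seen only on the $E_2$-page.
\end{rem}

\section{The Tate cohomology of $P^1$}\label{sec_tate}

In this section we compare $M$ and $T$ after reducing modulo $I$ and retaining only the operation $P^1$.

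\subsection{Blocks and weights}

By a \emph{$D$-module} we mean a graded comodule over $k[t_1]/(t_1^3)$. Equivalently, it is a $k$-vector space, graded in degrees divisible by $4$, with an operator $D$ of degree $-4$ such that $D^3=0$. On tensor products $D$ obeys the Leibniz rule. On cohomology, which we grade negatively, $D=P^1$. Every $D$-module is a sum of cyclic \emph{blocks} of length $1$, $2$ or $3$, and those of length $3$ are free.

The group $\Ext_D^s(N)$ is $\ker D^2/\operatorname{im}D$ for $s$ odd, and $\ker D/\operatorname{im}D^2$ for $s>0$ even. In particular $\Ext_D(k)=\Lambda(\alpha)\otimes k[\beta]$.

\begin{defn}
The \emph{weight} of a class in $\Ext^{s,t}$ is $t-6s$. Let $C$ be a $D$-module, or a complex of $D$-modules that is bounded below in both homological and internal degree. Put
\[\hH(C)=\beta^{-1}\Ext_D(C)/(\beta-1),\qquad\cH(C)=\hH(C)/\alpha.\]
\end{defn}

Since $\beta$ has weight $0$, these groups are graded by weight. The class $\alpha$ has weight $-2$, and connecting homomorphisms lower weight by $6$. The filtration $s$ is odd exactly when the weight is $2$ modulo $4$, and we then call the class \emph{odd}. Homology of $C$ in homological degree $j$ and internal degrees $\geq m$ contributes to $\hH(C)$ only in weights $\geq m+6j-2$.

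\begin{lem}\label{lem_kunneth}\leavevmode
\begin{enumerate}
\item $\hH(C)$ is free over $\Lambda(\alpha)$. If $C$ is a module, $\cH(C)$ has one basis element for each block of length $1$ or $2$, whose weight is the average degree of the block.
\item The product map $\cH(C)\otimes\cH(C')\to\cH(C\otimes C')$ is an isomorphism, for two modules or for two complexes as above. On modules of finite type, $\cH$ commutes with duality.
\item A map which is injective, or surjective, on $\cH$ is so on $\hH$.
\end{enumerate}
\end{lem}
\begin{proof}
Free blocks have no Tate cohomology. A block of length $2$ is a syzygy of $k$, so its $\hH$ is a shift of $\hH(k)=\Lambda(\alpha)$. If it occupies degrees $d$ and $d+4$, its two classes have weights $d+2$ and $d$. This proves (1) for modules. A bounded complex is isomorphic to a module in the stable module category. In a given range of weights, a general complex can be replaced by a bounded truncation. This proves (1).

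By (1), the map $\hH(C)\otimes_{\Lambda(\alpha)}\hH(C')\to\hH(C\otimes C')$ is a transformation of homological functors of $C$ which preserve sums. It is an isomorphism for $C=k$, hence for modules and bounded complexes, and hence in general by truncation. Duality is checked on blocks. Finally, (3) holds for any map of free $\Lambda(\alpha)$-modules.
\end{proof}

\begin{lem}\label{lem_poly}
There are the following decompositions of $D$-modules.
\begin{enumerate}
\item If $Dx=u$ and $Du=0$, then $k[x,u]=k[x^3]\otimes(k\oplus\langle x,u\rangle\oplus\mathrm{free})$.
\item $k[x,Dx,D^2x]=k[x^3]\otimes(k\oplus\mathrm{free})$.
\item If $Dx_a=x_{a-1}^3$ for $a\geq2$, then $k[x_1^3,x_2,x_3,\dots]=\bigotimes_{a\geq2}(k\oplus\langle x_a,x_{a-1}^3\rangle\oplus\mathrm{free})$.
\end{enumerate}
Moreover, for a commutative algebra $C$ in $D$-modules, the \emph{Frobenius} $\Fr\colon C\to\cH(C)$, $x\mapsto[x^3]$, is a natural ring map which kills the image of $D$.
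\end{lem}
\begin{proof}
For (1), the part of $k[u]\{1,x,x^2\}$ of polynomial degree $n\geq2$ is a single free block. For (2), let $V_n$ be the part of $k[Dx,D^2x]\{1,x,x^2\}$ of polynomial degree $n$. Then $V_1$ is free. For $n\geq2$, multiplication by $D^2x$ embeds $V_{n-1}$ in $V_n$, and the quotient is the free block just found. So $V_n$ is free for all $n\geq1$. For (3), the algebra is the tensor product of the $D$-submodules $k[x_{a-1}^3]\{1,x_a,x_a^2\}$. The last assertion follows from the universal case (2), where $(Dx)^3$ lies in the free summand $V_3$.
\end{proof}

Our main example of (3) is the comodule algebra
\[K=k[t_1^3,t_2,t_3,\dots]\subset\BP_*\BP/I,\qquad Dt_a=t_{a-1}^3.\]
It is coinduced from the $D$-module $k$. Thus $D$-linear maps $X/I\to k$ correspond to comodule maps $X\to K$, and $\Ext(X\otimes K)=\Ext_D(X/I)$. By the two lemmas,
\begin{equation}\label{eq_HK}
\cH(K)\text{ is exterior on generators of weights }2\cdot3^a-4,\quad a\geq2.
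\end{equation}

Every comodule is a quotient of a $\BP_*$-free one (\cite{Hov04}), so we may replace a bounded below complex $X$ of comodules by a complex of $\BP_*$-free comodules. If $X$ is in nonnegative internal degrees, the replacement can be taken to be so too. We do this without comment, and write
\[\ov X=X\otimes^{\mathbb L}_{\BP_*}k.\]
Thus $\ov M=H_*\MS$, whereas $\ov T$ has homology in positive homological degrees.

\subsection{The case of $\MS$}

Since $H^4\BS=0$, the Thom class is killed by $P^1$. So the Thom isomorphism $\ov M\cong H_*\BS$ is $D$-linear, and the Thom class defines a map of comodule algebras $\ov M\to K$. By Lemma~\ref{lem_kunneth}, $\cH(\ov M)$ and $\cH(H^*\BS)$ are dual Hopf algebras.

\begin{prop}\label{prop_cohomology}
Put $z_i=\Fr(p_{3i})$. Then $z_1=0$, and $\cH(H^*\BS)$ is the tensor product of $k[z_2,z_3,\dots]$ with an exterior algebra on odd generators of weights
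\[-(2\cdot3^a+4)\quad(a\geq2),\qquad-(2\cdot3^a-4)\quad(a\geq3).\]
\end{prop}
\begin{proof}
We choose polynomial generators of $H^*\BS$ on which $D$ can be computed exactly. The splitting principle gives $P^1p_j=2p_1p_j-2(j+1)p_{j+1}$, so on $\BS$ we have
\begin{equation}\label{eq_wu}
Dp_j=(j+1)p_{j+1}.
\end{equation}

Let $y_1$ generate $H^8\BS$, and put $y_a=P^{3^{a-1}}y_{a-1}$ for $a\geq2$. On $K(\Z,3)$ we have $P^{3^{a-1}}\iota=0$ for $a\geq2$, and so $Q_a\iota=P^{3^{a-1}}Q_{a-1}\iota$. Hence $y_a$ restricts to $\pm Q_a\iota$, and is a generator. The Adem relation for $P^1P^{3^{a-1}}$ gives
\[Dy_a=P^{3^{a-1}+1}y_{a-1}=y_{a-1}^3\qquad(a\geq2).\]
The map $\BS\to K(\Z,8)$ has $11$-connected fiber, so $Dy_1\neq0$. Therefore $Dy_1=\pm p_3$ and $D^2y_1=\pm p_4$. The classes $y_1,Dy_1,D^2y_1,y_2$ are our generators in degrees $8$ through $20$.

The remaining degrees come in triples $12i$, $12i+4$, $12i+8$ with $i\geq2$. Call $i$ \emph{exceptional} if $12i+8=|y_a|$ for some $a\geq3$. If $i$ is not exceptional, \eqref{eq_wu} shows that $p_{3i},Dp_{3i},D^2p_{3i}$ are generators.

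If $i$ is exceptional, let $q_aU\in H^{12i}\MS$ be the pullback along $\ov M\to K$ of the functional ``coefficient of $t_{a-1}^3$''. From the formula for $D$ on $K$, we see that $(Dq_a)U$ is, up to sign, the coefficient of $t_a$, and that $D^2q_a=0$. The coefficient of $t_a$ is a primitive Steenrod operation sending a two-dimensional class to its $3^a$th power, up to sign. So $\pm Dq_a$ is the Newton polynomial of index $(3^a-1)/2=3i+1$ in the Pontryagin classes. This index is prime to $3$, so $Dq_a$ is indecomposable, and hence so is $q_a$. We use $q_a,Dq_a,y_a$ as generators.

Altogether, as an algebra in $D$-modules,
\begin{equation}\label{eq_gens}
H^*\BS=k[y_1,Dy_1,D^2y_1,y_2,y_3,\dots]\otimes\bigotimes_{a\geq3}k[q_a,Dq_a]\otimes\bigotimes_{i}k[p_{3i},Dp_{3i},D^2p_{3i}],
\end{equation}
where the last product is over the non-exceptional $i\geq2$. The first factor contains $k[y_1^3,y_2,y_3,\dots]$. The quotient by this submodule is free, as one sees from Lemma~\ref{lem_poly}(2) by filtering according to the degree in $y_2,y_3,\dots$.

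Lemmas~\ref{lem_kunneth} and~\ref{lem_poly} now show that $\cH(H^*\BS)$ is exterior on the blocks $\langle y_a,y_{a-1}^3\rangle$ and $\langle q_a,Dq_a\rangle$, tensored with a polynomial algebra on the $\Fr(q_a)$ and the non-exceptional $z_i$. The Frobenius kills all the other generators in \eqref{eq_gens}. Indeed, it kills the image of $D$, and $y_a^3$ is the socle of a block of length $2$, so its class is a multiple of $\alpha$. In particular $z_1=\pm\Fr(Dy_1)=0$. For exceptional $i$ we have $p_{3i}\equiv\pm q_a$ modulo decomposables, so $z_i$ can replace $\Fr(q_a)$ as a polynomial generator.
\end{proof}

By \eqref{eq_wu}, $\Fr(p_j)=0$ unless $3$ divides $j$. The coproduct of $z_i$ is therefore $\sum_jz_j\otimes z_{i-j}$, with $z_0=1$ and $z_1=0$. So $k[z_2,z_3,\dots]$ is a sub-Hopf algebra, isomorphic after regrading to $H^*\mathrm{BSU}$. Let $\cP$ be its dual. It is a quotient of $\cH(\ov M)$, and, like $H_*\mathrm{BSU}$, it is a polynomial algebra. It has one generator in each weight $36i$ with $i\geq2$.

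Next we detect the odd generators by operations that are defined for all comodules. Fix $a\geq2$ and put $S_a=k[v_a]/(v_a^2)$. Killing the other generators defines a map of Hopf algebroids
\[(\BP_*,\BP_*\BP)\to(S_a,S_a[t_1]/(t_1^3)),\]
where the target is a Hopf algebra with $t_1$ primitive. Modulo $v_a$ this is standard. The coefficient of $v_a$ in $\eta_R(v_i)-v_i$, or in the reduced coproduct of $t_i$, can be nonzero only if $i>a$. It then has degree at least $36$, so it vanishes in $k[t_1]/(t_1^3)$ and in its tensor square.

For a complex $X$ of $\BP_*$-free comodules we thus have a short exact sequence of complexes of $D$-modules
\[0\to v_a\ov X\to X\otimes S_a\to\ov X\to0.\]
Its connecting map induces a natural operation $\delta_a$ on $\cH(\ov X)$, which lowers weight by $|v_a|+6=2\cdot3^a+4$. On $\cH(\ov M)$ it is an odd derivation.

\begin{lem}\label{lem_odd}\leavevmode
\begin{enumerate}
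\item For $a\geq2$ there is a class $e_a\in\cH(\ov M)$ of weight $2\cdot3^a+4$ with $\delta_ae_a=\pm1$.
\item For $a\geq3$ there is a class $f_a\in\cH(\ov M)$ of weight $2\cdot3^a-4$ which maps to an exterior generator of $\cH(K)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (2), the block $\langle q_a,Dq_a\rangle$ is a summand of $H^*\BS$, and by construction it is the image of a block of the dual of $K$. So $\cH(\ov M)\to\cH(K)$ is nonzero in weight $2\cdot3^a-4$. By \eqref{eq_HK}, the target has no decomposables in this weight.

For (1), choose a Thom class $u\in\BP^0\mathrm{MSpin}$. Write $r_1u=su$, where $r_1$ is the operation dual to $t_1$. Then $s\in\BP^4\BSpin$ reduces to $\pm p_1$. Let $Z$ be the Postnikov truncation of connective Morava $K$-theory with $\pi_*Z=S_a$. Its $k$-invariant is $\pm Q_a$. Since $p_1$ vanishes on $\BS$, the image of $s$ in $Z^4\BS$ is $v_ay$ for a unique $y\in H^{2\cdot3^a+2}\BS$.

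We claim that $y$ is indecomposable. Let $\tilde p\in H^4(\BSpin,\BS)$ be the unique lift of $p_1$. Compare the long exact sequence of this pair with that of the cofiber sequence $\Sigma^{|v_a|}Hk\to Z\to Hk$. The usual chase, starting from $s$, shows that the coboundary of $y$ is $\pm Q_a\tilde p$. There is no indeterminacy, since $H^3\BS=0$. Now restrict to the pair $(\ast,K(\Z,3))$. Since $\iota$ transgresses to $\pm p_1$, the class $\tilde p$ restricts to the coboundary of $\pm\iota$. Hence $y$ restricts to $\pm Q_a\iota$, and so $y\equiv\pm y_a$ modulo decomposables.

In the monomial basis given by \eqref{eq_gens}, let $m_0,m_1\in\ov M$ be the coefficients of $y_a$ and of $y_{a-1}^3$. Then $Dm_1=\pm m_0$ and $Dm_0=0$. So $m_1$ represents a class $e_a\in\Ext^1_D(\ov M)$ of the required weight. If $\tilde m_1\in M\otimes S_a$ lifts $m_1$, then $\delta_ae_a$ is represented by $D^2\tilde m_1/v_a$, which has degree zero. Since $r_1$ acts trivially on $S_a$, we find
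\[\langle u,D^2\tilde m_1\rangle=\pm\langle su,D\tilde m_1\rangle=\pm v_a\,m_0(y)=\pm v_a.\qedhere\]
\end{proof}

\begin{prop}\label{prop_homology}
Let $\ov w_2,\ov w_3,\ldots\in\cH(\ov M)$ be any homogeneous lifts of polynomial generators of $\cP$. Then
\[\cH(\ov M)=L\otimes k[\ov w_2,\ov w_3,\dots],\qquad L:=\Lambda(e_2,e_3,\dots,f_3,f_4,\dots).\]
\end{prop}
\begin{proof}
By Borel's theorem (\cite[Theorem 7.11]{MM}), the algebra $\cH(\ov M)$ is the tensor product of an exterior algebra on its odd indecomposables with its quotient by the ideal generated by the odd classes. That quotient surjects onto $\cP$. By Lemma~\ref{lem_odd} the $e_a$ and $f_a$ are indecomposable, and their weights are distinct. By Proposition~\ref{prop_cohomology}, $\cH(\ov M)$ has the same Poincaré series as $L\otimes\cP$. So there are no further odd indecomposables, and the quotient equals $\cP$.
\end{proof}

\subsection{The case of $\tmf$}

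\begin{prop}\label{prop_tmf}
The map $\phi$ restricts to an isomorphism $L\to\cH(\ov T)$.
\end{prop}
\begin{proof}
We first describe the homology of $\ov T$. In $T$ we have $v_1\equiv\pm b_2$ modulo $3$, since this is the Hasse invariant. We have $v_2\equiv\pm b_4^2$ modulo $(3,b_2)$, for degree reasons and because $y^2=x^3-x$ has height $2$. So $3,v_1,v_2$ is a regular sequence, with quotient
\[B=k[b_4,b_6,t_2,t_3,\dots]/(b_4^2).\]
After a faithfully flat extension of $B$, a translation makes $b_6$ zero. The formal group is then defined over the graded ring $k[b_4]/(b_4^2)$, which vanishes in the degree of every $v_a$ with $a\geq1$. So the $3$-series is zero over $B$, and all the $v_a$ vanish there. It follows that
\[H_*(\ov T)=B\otimes\Lambda(\tau_3,\tau_4,\dots)\]
as a $B$-module, where $\tau_a$ has homological degree $1$ and internal degree $|v_a|$.

Since $B$ is zero in degree $4$, its augmentation is $D$-linear. This gives a map $B\to K$ through which $\ov M\to K$ factors. It classifies the curve $y^2=x^3$ with a general $3$-typical coordinate. So it sends $b_4$ to $0$, $b_6$ to $\pm t_1^3$, and $t_a$ to $\pm t_a$ modulo decomposables. We obtain an exact sequence of $D$-modules
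\begin{equation}\label{eq_B}
0\to\Sigma^8K\xrightarrow{\ b_4\ }B\to K\to0.
\end{equation}
Translation sends $b_6$ to $b_6+b_4r+r^3$, so $Db_6=\pm b_4$. A lift of $t_2\in K$ to $B$ is sent by $D$ to $\pm b_6$. Hence $b_4$ is in the image of $D^2$.

\emph{Injectivity.} The kernel of $\cH(\ov M)\to\cH(\ov T)$ is stable under the $\delta_a$, and it maps to zero in $\cH(K)$. Filter $\cH(\ov M)$ and $\cH(K)$ by powers of their augmentation ideals. By Lemma~\ref{lem_odd} and a comparison of weights, $\delta_a$ induces $\pm\partial/\partial e_a$ on the associated graded algebra. For the same reasons, the associated graded of the map to $\cH(K)$ kills the $e_a$ and the $\ov w_i$, and is injective on $\Lambda(f_3,f_4,\dots)$.

Let $\lambda\in L$ be nonzero, and choose a monomial $e_{a_1}\cdots e_{a_m}f_{b_1}\cdots f_{b_n}$ in its leading form. Then $\delta_{a_1}\cdots\delta_{a_m}\lambda$ has nonzero image in $\cH(K)$. So $\lambda$ is not in the kernel.

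\emph{Surjectivity.} We bound the Poincaré series $\ps$ of $\hH(\ov T)$ coefficientwise. Put
\[G=(1+q^{-2})\prod_{a\geq3}(1+q^{2\cdot3^a-4}),\]
so that $\ps\hH(K)=(1+q^{14})G$. Let $V$ be the kernel of $\hH(\Sigma^8K)\to\hH(B)$. Multiplication by $b_4$ is zero on $\hH(B)$, because $b_4$ is in the image of $D^2$. So $V$ contains the $8$-fold shift of the image of $\hH(B)\to\hH(K)$. By Lemmas~\ref{lem_odd}(2) and~\ref{lem_kunneth}(3), this gives $\ps V\geq q^8G$. The long exact sequence of \eqref{eq_B} now shows that
\[\ps\hH(B)=(1+q^8)(1+q^{14})G-(1+q^6)\ps V\leq(1+q^{22})G.\]

Filter $H_*(\ov T)$ by the $B$-submodules generated in bounded internal degree. These are $D$-stable, and the quotients are sums of shifts of $B$, one for each monomial in the $\tau_a$. Each $\tau_a$ shifts weight by $|v_a|+6$. Therefore
\[\ps\hH(\ov T)\leq(1+q^{22})\,G\prod_{a\geq3}(1+q^{2\cdot3^a+4})=(1+q^{-2})\ps L.\]
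Since $\ps\hH(\ov T)=(1+q^{-2})\ps\cH(\ov T)$, the injection $L\to\cH(\ov T)$ is an isomorphism.
\end{proof}

\section{The Adams--Novikov spectral sequence of $\MS$}\label{sec_anss}

In this section we lift the polynomial generators of $\cP$ to the $E_2$-term, and then use the maps $\zeta_J$ to find the differentials. For a complex $X$ of comodules we put
\[\hExt(X)=\beta^{-1}\Ext(X)/(\beta-1),\]
and we write $\hExt_e(X)$ for its part of weight $e$.

\subsection{A Hurewicz lemma}

Call a complex of comodules \emph{admissible} if it is bounded below, lies in nonnegative internal degrees, and has finitely generated total homology over $\Z_{(3)}$ in each internal degree. Admissible complexes are closed under fibers and derived tensor products, and their groups $\Ext^{s,t}$ are finitely generated.

\begin{lem}\label{lem_hurewicz}
Let $X$ be admissible, and suppose that $\cH(\ov X)$ lies in weights $\geq d$. Then $\hExt_e(X)=0$ for $e<d-2$, and $\hExt(X)\to\hH(\ov X)$ is surjective in weight $d$.
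\end{lem}
\begin{proof}
Suppose that $X$ lies in homological degrees $\geq-c$. The resolution of $k$ by the comodules $K\otimes_k(K/k)^{\otimes j}$ gives a spectral sequence
\[\Ext_D^{s-j,t}\big((K/k)^{\otimes j}\otimes_k\ov X\big)\Longrightarrow\Ext^{s,t}(X/I).\]
The comodule $K/k$ begins in degree $12$, so only finitely many $j$ contribute for each $t$. If $s-j>c$, the group on the left is Tate cohomology. By Lemma~\ref{lem_kunneth} it vanishes unless $t-6(s-j)\geq12j+d-2$, which implies $t-6s\geq d-2$. If $s-j\leq c$, it vanishes unless $t\geq12j\geq12(s-c)$. Hence there is an $s_0$ such that $\Ext^{s,t}(X/I)=0$ in the region
\[s\geq s_0,\qquad t-6s<d-2.\]

This region is stable under decreasing $t$. In any bounded range of degrees, $\BP_*/3$ has a finite filtration by subcomodules whose quotients are nonnegative shifts of $k$. So $\Ext^{s,t}(X/3)$ vanishes in the same region. By Nakayama's lemma, so does $\Ext^{s,t}(X)$. This proves the first claim.

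Let $F$ be the fiber of $\BP_*\to K$. Its homology is $I$ in degree $0$ and $K/k$ in degree $-1$. Thus $\hH(\ov F)$ lies in weights $\geq-2$, and $\cH(\ov F)$ lies in weights $\geq0$. By Lemma~\ref{lem_kunneth}, the first claim applies to $F\otimes X$ with the same $d$. So the last term vanishes in the exact sequence
\[\hExt_d(X)\to\hExt_d(X\otimes K)=\hH_d(\ov X)\to\hExt_{d-6}(F\otimes X).\qedhere\]
\end{proof}

Inverting $\beta$ loses nothing in positive filtration for $\MS$.

\begin{lem}\label{lem_periodic}
The map $\beta\colon\Ext^s(M)\to\Ext^{s+2}(M)$ is bijective for $s>0$ and surjective for $s=0$. Its kernel consists of permanent cycles.
\end{lem}
\begin{proof}
The comodule $\BP_*Y$ is free on $1,t_1,t_1^2$. Differentiation in $t_1$ gives an exact sequence
\[0\to\BP_*\to\BP_*Y\to\Sigma^4\BP_*Y\to\Sigma^{12}\BP_*\to0,\]
which represents $\pm\beta$. Tensor it with $M$. By Fact~\ref{fact_string}(2), the two middle terms have no higher $\Ext$, which proves the first assertion. It also shows that the kernel of $\beta$ is the image of $\Ext^0(M\otimes\BP_*Y)=\pi_*(\MS\wedge Y)$ under projection to the top cell.
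\end{proof}

\subsection{The $E_2$-term}

\begin{thm}\label{thm_E2}
There are classes $\widetilde\Delta\in\Ext^{0,24}(M)$ and $w_i\in\Ext^{0,36i}(M)$, for $i\geq2$, such that $\phi(\widetilde\Delta)=\Delta$, the $w_i$ map to polynomial generators of $\cP$, and
\[\beta^{-1}\Ext(M)=\Lambda(\alpha)\otimes k[\beta^{\pm1},\widetilde\Delta,w_2,w_3,\dots].\]
\end{thm}
\begin{proof}
We construct the $w_i$ inductively, with the additional property that $\phi(w_i)=0$. Let $n\geq1$, suppose that $w_2,\dots,w_n$ are given, and put $d=36(n+1)$. For $1\leq j\leq n$, let $M_j$ be the Koszul complex of $M$ on $w_2,\dots,w_j$, so that $M_1=M$. Then $\phi$ extends to a map $M_n\to T$. Let $F_n$ be its fiber.

By Proposition~\ref{prop_homology}, the images of the $w_i$ form a regular sequence in $\cH(\ov M)$. Using Lemma~\ref{lem_kunneth}(3) we get
\[\cH(\ov M_n)=L\otimes k[\ov w_{n+1},\ov w_{n+2},\dots].\]
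By Proposition~\ref{prop_tmf} this surjects onto $\cH(\ov T)$, so $\cH(\ov F_n)$ is the kernel. The kernel begins in weight $d$, where it is spanned by $\ov w_{n+1}-\lambda$ for some $\lambda\in L$. Lemma~\ref{lem_hurewicz}, applied to $F_n$, now has two consequences:
\begin{itemize}
\item[(a)] $\hExt(M_n)\to\hExt(T)$ is an isomorphism in weights less than $d-2$;
\item[(b)] some class in $\hExt_d(M_n)$ maps to $\ov w_{n+1}-\lambda$ in $\cH(\ov M_n)$.
\end{itemize}

Take $n=1$ for a moment. By (a) and Lemma~\ref{lem_periodic}, some class in $\Ext^{0,24}(M)$ maps to $\Delta$ modulo $(3,c_4,c_6)$. The forms $c_4$ and $c_6$ lift by Fact~\ref{fact_string}(3). So $\Ext^0(M)\to\Ext^0(T)$ is surjective, and we fix lifts $\tilde c_4,\tilde c_6,\widetilde\Delta$.

Returning to general $n$, we lift the class in (b) to $M$. Call a weight \emph{allowed} if it is $0$ or $10$ modulo $12$. By Fact~\ref{fact_tmf}(2), $\hExt(T)$ lies in allowed weights. For $2\leq j\leq n$ there is an exact sequence
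\begin{equation}\label{eq_koszul}
\hExt_{e-36j}(M_{j-1})\xrightarrow{\ w_j\ }\hExt_e(M_{j-1})\to\hExt_e(M_j)\to\hExt_{e-36j-6}(M_{j-1}),
\end{equation}
and all of these groups vanish in weights below $-2$. Starting from (a), descending induction on $j$ and ascending induction on $e$ show that $\hExt_e(M_j)=0$ whenever $e<d-2$ is not allowed. The weight $d-36j-6$ is of this kind. So \eqref{eq_koszul} shows that $\hExt_d(M)\to\hExt_d(M_n)$ is surjective.

By Lemma~\ref{lem_periodic}, the class in (b) therefore comes from some $w_{n+1}\in\Ext^{0,d}(M)$. Its image in $\cP$ is a polynomial generator. After subtracting a polynomial in $\tilde c_4,\tilde c_6,\widetilde\Delta$, we may assume that $\phi(w_{n+1})=0$. This does not change the image in $\cP$, which is zero in weights $8$, $12$ and $24$. The induction is complete.

Letting $n$ grow, we see that every $\hExt(M_j)$ lies in allowed weights. No two allowed weights differ by $6$ modulo $12$, so the last map in \eqref{eq_koszul} is always zero. Thus $w_2,w_3,\dots$ is a regular sequence in $\hExt(M)$. By (a), the quotient is $\hExt(T)=\Lambda(\alpha)\otimes k[\Delta]$. The theorem follows.
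\end{proof}

\begin{prop}\label{prop_Phi}
The maps $\Phi_J$ induce an isomorphism
\[\Phi\colon\beta^{-1}\Ext(M)\to\bigoplus_J\Sigma^{36|J|}\beta^{-1}\Ext(T).\]
\end{prop}
\begin{proof}
Only finitely many $J$ contribute in each weight. The map $\Phi$ is linear over $\Lambda(\alpha)\otimes k[\beta^{\pm1}]$, and by Corollary~\ref{cor_linear} it carries multiplication by $\widetilde\Delta$ to multiplication by $\Delta$. So it is a map of free modules over $\Lambda(\alpha)\otimes k[\beta^{\pm1},\Delta]$. By Theorem~\ref{thm_E2}, the source has a basis of monomials $w_{J'}=\prod_{j\in J'}w_j$.

By Proposition~\ref{prop_genus}, the matrix entry $\Phi_J(w_{J'})$ is zero if $|J|>|J'|$. If $|J|=|J'|$, it is the pairing of $\Fr(p_{3J})=\prod_{j\in J}z_j$ with the image of $w_{J'}$ in $\cP$. These two families are bases of $k[z_2,z_3,\dots]$ and of its dual. So the matrix is block triangular, with invertible diagonal blocks.
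\end{proof}

\subsection{The differentials}

\begin{thm}\label{thm_main}
The map $(\zeta_J)_J$ sends $\Tors\pi_n\MS$ isomorphically onto the subgroup
\[\bigoplus_J\Tors\pi_{n-36|J|}\tmf\ \subset\ \prod_J\pi_{n-36|J|}\TMF.\]
\end{thm}
\begin{proof}
In the Adams--Novikov spectral sequences of $\MS$, $\tmf$ and $\TMF$, the kernel of $\beta$ on $E_2$ lies in filtration zero and consists of permanent cycles (Lemma~\ref{lem_periodic} and Fact~\ref{fact_tmf}). Dividing by it gives spectral sequences $\ov E_r$, which agree with the original ones in positive filtration. In each case $\ov E_2$ is the part of $\beta^{-1}E_2$ in filtration $\geq0$.

The differentials of Fact~\ref{fact_tmf}(3) preserve the quantity $\lfloor a/3\rfloor$, where $a$ is the exponent of $\Delta$. Hence $\ov E_r(\tmf)$ is a direct summand of $\ov E_r(\TMF)$, as a spectral sequence. The $\zeta_J$ induce a map of spectral sequences
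\[\ov E_r(\MS)\to\prod_J\Sigma^{36|J|}\ov E_r(\TMF).\]
For $r=2$, Lemma~\ref{lem_realize} and Proposition~\ref{prop_Phi} show that this map is injective, with image the sum of the $\tmf$ summands. Taking homology repeatedly, we obtain
\begin{equation}\label{eq_ss}
\ov E_r(\MS)\cong\bigoplus_J\Sigma^{36|J|}\ov E_r(\tmf)\qquad(2\leq r\leq\infty).
\end{equation}

For all three spectra, the zero line is torsion free and the positive filtration part of $E_\infty$ is finite in each stem. So the torsion is exactly the subgroup of positive filtration. For $\TMF$, the torsion classes in stems $3,10,13,20,27,30,37,40$ modulo $72$ have filtrations $1,2,3,4,1,6,3,8$. These eight stems are distinct modulo $36$. So for a fixed $n$, the torsion of $\pi_n\MS$ and of all the groups $\pi_{n-36|J|}\TMF$ is concentrated in one and the same filtration. There are therefore no extension problems and no jumps in filtration, and the theorem follows from \eqref{eq_ss} with $r=\infty$.
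\end{proof}

\section{Further applications}\label{sec_app}

\subsection{String bordism away from $2$}

In this subsection nothing is implicitly localized.

\begin{cor}\label{cor_groups}
The group $\pi_n\MS[\frac12]$ is the direct sum of the following two groups.
\begin{enumerate}
\item A free $\Z[\frac12]$-module, whose rank is the number of partitions of $n/4$ with no part equal to $1$. The rank is zero if $4\nmid n$.
\item The group $(\Z/3)^{g(m)}$ if $n=36m+\epsilon$ with $m\geq0$ and $\epsilon\in\mathcal E$, and zero otherwise.
\end{enumerate}
An element of $\pi_n\MS[\frac12]$ is zero if and only if its Pontryagin numbers and its images under all the $\zeta_J$ vanish.
\end{cor}
\begin{proof}
The groups $\pi_n\MS$ are finitely generated. Rationally they are dual to $\mathbb Q[p_2,p_3,\dots]$, so the classes with vanishing Pontryagin numbers are the torsion classes. There is no $p$-torsion for $p\geq5$ (\cite{Gia71}, \cite{Hov08}). Now apply Theorem~\ref{thm_main}. In dimension $36m+\epsilon$ it gives one $\Z/3$ for each pair $(a,J)$ with $a\geq0$ and $2a+|J|=m$, and there are $g(m)$ such pairs.
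\end{proof}

\begin{cor}
The Witten genus $\pi_n\MS\to\pi_n\tmf$ is an isomorphism on odd torsion for $n<75$. For $n=75$, its kernel on odd torsion is $\Z/3$.
\end{cor}
\begin{proof}
The smallest nonempty partition is $J=(2)$, and it first contributes in dimension $72+3$.
\end{proof}

\subsection{Multiplicative structure}

\begin{cor}\label{cor_mult}
The classes $w_i$ of Theorem~\ref{thm_E2} can be chosen to be permanent cycles. The class $\widetilde\Delta^3$ is a permanent cycle, and
\[d_5(\widetilde\Delta)=\pm\alpha\beta^2,\qquad d_9(\alpha\widetilde\Delta^2)=\pm\beta^5.\]
Let $V\in\pi_{72}\MS$ and $W_i\in\pi_{36i}\MS$ represent $\widetilde\Delta^3$ and $w_i$. Then the $3$-torsion of $\pi_*\MS$ is a free module over $\F_3[V,W_2,W_3,\dots]$, with one generator in each dimension $\epsilon\in\mathcal E$.
\end{cor}
\begin{proof}
By the triangularity in the proof of Proposition~\ref{prop_Phi}, we can change $w_i$ by a multiple of $\widetilde\Delta$ so that $\Phi_J(w_i)=0$ in $k[\Delta]$ for all $|J|<i$. The conclusions of Theorem~\ref{thm_E2} are unaffected. Each $\Phi_J(w_i)$ is now a constant, so $w_i$ is a permanent cycle by \eqref{eq_ss}.

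By Corollary~\ref{cor_linear}, $\Phi(\widetilde\Delta^a)$ is the class $\Delta^a$ in the summand of the empty partition. So \eqref{eq_ss} gives the statements about $\widetilde\Delta$. It follows that in positive filtration $E_\infty$ is free over $k[\widetilde\Delta^3,w_2,w_3,\dots]$ on
\[\alpha,\quad\beta,\quad\alpha\beta,\quad\beta^2,\quad\alpha\widetilde\Delta,\quad\beta^3,\quad\alpha\beta\widetilde\Delta,\quad\beta^4.\]
The torsion in each stem lies in a single filtration, so the same is true in homotopy.
\end{proof}

For example, the first class of odd order that the Witten genus misses is the product of the $72$-dimensional class $W_2$ with $\alpha\in\pi_3\MS_{(3)}$.

\begin{ques}
Is \eqref{eq_ss} induced by a splitting of spectra? More precisely, is $\MS_{(3)}$ a wedge of suspensions of $\BP$ together with one copy of $\Sigma^{36|J|}X$ for each $J$, for a single spectrum $X$?
\end{ques}

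\end{document}
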